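\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]

\newcommand{\on}{\operatorname}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fc}{{\mathfrak c}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fl}{{\mathfrak l}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\ft}{{\mathfrak t}}
\newcommand{\fu}{{\mathfrak u}}
\newcommand{\tg}{\tilde{\mathfrak g}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bK}{{\mathbb K}}
\newcommand{\bX}{{\mathbb X}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cR}{{\mathcal R}}
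\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\Gr}{{\on{Gr}}}
\newcommand{\IC}{{\on{IC}}}
\newcommand{\Ad}{\on{Ad}}
\newcommand{\Spec}{\on{Spec}}
\newcommand{\ord}{\on{ord}}
\newcommand{\gr}{\on{gr}}
\newcommand{\ab}{{\mathrm{ab}}}
\newcommand{\reg}{{\mathrm{reg}}}
\newcommand{\git}{/\!\!/}

\numberwithin{equation}{section}

\title[Symplectic singularities and derived Satake]{Symplectic singularities from the derived Satake correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a complex reductive group with Langlands dual $G^\vee$. Given a homomorphism of reductive groups $K\to G^\vee$ and a representation $N$ of $K$, the derived Satake category produces an affine Hamiltonian $G$-scheme, the S-dual of $T^*(G^\vee\times^KN)$. We prove that it is always a normal variety of finite type with symplectic singularities, and we recover it from a Coulomb branch and the regular centralizer. The result applies to the Moore--Tachikawa varieties in all types, to the affine closure of $T^*(G/U_P)$ for every parabolic subgroup $P$, and to the S-dual of the cotangent bundle of every smooth affine spherical variety.
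\end{abstract}
\maketitle

\section*{Introduction}
Let $G^\vee$ be a complex reductive group and $G$ its Langlands dual. The derived Satake equivalence \cite{BF} describes equivariant complexes on the affine Grassmannian of $G^\vee$ by $G$-equivariant sheaves on $\fg^*$. Zhu \cite{Zh} compared the two sides over the regular elements, where sheaves become modules over the regular centralizer $J$. He matched the extensions of constant sheaves on orbits with line bundles on the partial Grothendieck alterations. A related description of costalks was later found by Ginzburg and Riche \cite{GR}. Zhu was concerned with integer coefficients, and for progress in that direction we refer to \cite{Ri,BR,DT}. Here the coefficients are complex, and we apply the same tools to the spaces that the equivalence has since been used to construct.

A commutative algebra in the derived Satake category gives an affine Hamiltonian $G$-scheme. Braverman, Finkelberg and Nakajima \cite{BFN2} obtained in this way the schemes $W^b_G$ of Ginzburg and Kazhdan \cite{GK2}, which realize the topological field theory conjectured by Moore and Tachikawa \cite{MT}; see also \cite{Bi,CM}. The same procedure attaches to a smooth affine $G^\vee$-variety $X$ the S-dual of $T^*X$ \cite{Na}. Its coordinate ring is the Plancherel algebra of relative Langlands duality \cite{BZSV}. These schemes are expected to be algebraic symplectic varieties, but their definition does not even show that they are of finite type.

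Several cases of this expectation are known. When $G$ is trivial one gets Coulomb branches. They are normal and of finite type by \cite{BFN1}, and they have symplectic singularities by Weekes \cite{We} for a class of quiver theories and by Bellamy \cite{Bel} in general. The affine closure of $T^*(G/U)$ is of finite type by \cite{GR}, and Gannon \cite{Ga} proved the conjecture of \cite{GK1} that it has symplectic singularities. In type $A$, the schemes $W^b_G$ and the affine closures of $T^*(G/U_P)$ are themselves Coulomb branches, by \cite{BFN2} and by Gannon and Webster \cite{GW}. To our knowledge, finite generation was open for both families in general type.

We prove the expectation for all homogeneous vector bundles $X=G^\vee\times^KN$ with $K$ reductive. This includes all the cases just listed. The singularities are controlled by a formula for the Liouville form on a finite cover: it is the product of the volume form of a Grothendieck alteration and the logarithmic form of a torus. We do not prove the smoothness that \cite{BZSV} predicts for suitable spherical $X$, and we do not treat positive characteristic.

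\section{Main results and notations}
\subsection{}\label{defs}
Put $\cO=\bC[[t]]$ and $F=\bC(\!(t)\!)$. For a connected reductive group $K$ let $\Gr_K=K(F)/K(\cO)$. A \emph{ring object} on $\Gr_K$ is a unital associative algebra for convolution in the ind-completion of the $K(\cO)\rtimes\Gm$-equivariant derived category, where $\Gm$ acts by loop rotation. If $\cF$ is a ring object, then $H_K(\cF):=H^*_{K(\cO)}(\Gr_K,\cF)$ is an algebra. Cohomology is always taken with bounded support. We use the following constructions from \cite[\S2]{BFN2}.
\begin{itemize}
\item The regular sheaf $\cR=\bigoplus_\nu\IC_\nu\otimes V_\nu^*$ on $\Gr_{G^\vee}$ corresponds to $\cO_G$ under the geometric Satake equivalence. It is a ring object with an action of $G$.
\item A finite dimensional representation $N$ of $K$ gives a ring object $\cE$ on $\Gr_K$. It is the direct image of the renormalized dualizing complex of the space of triples $\{[g,s]\in K(F)\times^{K(\cO)}N(\cO): gs\in N(\cO)\}$. The algebra $\cC=H_K(\cE)$ is the coordinate ring of the Coulomb branch $M_C(K,N)$.
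\item Ring objects are preserved by $\otimes^!$, and by $!$-pullback along the map of affine Grassmannians induced by a group homomorphism.
\end{itemize}

Fix connected reductive groups $G^\vee$ and $K$, a homomorphism $\varphi:K\to G^\vee$, and a representation $N$ of $K$. Define
\[\cF=\varphi^!\cR\otimes^!\cE,\qquad \cA=H_K(\cF),\qquad M=\Spec\cA.\]
We recall in \S\ref{abelian} why $\cA$ is commutative. Loop rotation gives it a Poisson bracket, and the action of $G$ has a moment map $\mu:M\to\fg^*\cong\fg$.

A normal variety has \emph{symplectic singularities} \cite{Bea} if its smooth locus carries a symplectic form that extends to a regular form on a resolution. Our main result is the following.

\begin{thm}\label{Main}
The scheme $M$ is an irreducible normal variety of finite type, of dimension $\dim G-\on{rk}G+2\on{rk}K$. Its Poisson structure is nondegenerate on the smooth locus, and $M$ has symplectic singularities. In particular $M$ is Gorenstein, has rational singularities, and has finitely many symplectic leaves.
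\end{thm}

\subsection{}
We state three special cases. The Moore--Tachikawa scheme $W^b_G$ is the scheme $M$ for the diagonal map $G^\vee\to(G^\vee)^b$ and $N=0$ \cite[\S5]{BFN2}.

\begin{cor}\label{MT}
For every connected reductive $G$ and every $b\geq1$, the scheme $W^b_G$ is a normal affine variety of dimension $b\dim G-(b-2)\on{rk}G$ with symplectic singularities.
\end{cor}

The values of the Moore--Tachikawa functor on other surfaces are obtained from the $W^b_G$ by products and Hamiltonian reductions, so all of them are of finite type. Arakawa \cite{Ar} identified $W^b_G$ with the associated variety of the genus zero chiral algebra of class $\mathcal S$. These vertex algebras are therefore quasi-lisse in all types.

\begin{cor}\label{parabolic}
Let $U_P$ be the unipotent radical of a parabolic subgroup $P\subset G$. The ring of functions on $T^*(G/U_P)$ is finitely generated, and its spectrum has symplectic singularities.
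\end{cor}

\begin{cor}\label{spherical}
Let $X$ be a smooth affine $G^\vee$-variety whose invariant functions are constant, for example a smooth affine spherical variety. Then the S-dual of $T^*X$ is a normal affine variety with symplectic singularities.
\end{cor}

\subsection{}
Two further results enter the proof of Theorem \ref{Main}. The first is

\begin{thm}\label{finite}
The algebra $\cA$ is a finitely generated commutative domain.
\end{thm}

For the second, let $\Sigma=\ft\git W$, let $\kappa:\Sigma\to\fg$ be the Kostant section, and let $J\to\Sigma$ be the centralizer of $\kappa$. Put $M^\reg=\mu^{-1}(\fg^\reg)$.

\begin{thm}\label{regular}
There is an isomorphism $M\times_\fg\kappa(\Sigma)\cong M_C(K,N)$, and hence
\[M^\reg\cong(G\times M_C(K,N))/J.\]
The restriction map $\cA\to\Gamma(M^\reg,\cO)$ is bijective.
\end{thm}

Descriptions of this shape are familiar in examples. For $W^b_G$ it is the definition of \cite{GK2}, and for spherical varieties it was proposed by Devalapurkar \cite{De}. See also \cite{Te,Ma,GW}.

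\subsection{Plan of the paper}
In \S\ref{Proof I} we localize to the torus fixed points and prove Theorem \ref{finite}. In \S\ref{Proof II} we restrict to the Kostant section and prove Theorem \ref{regular}. In \S\ref{Proof III} we compute the Liouville form and deduce Theorem \ref{Main} and its corollaries.

\subsection{Further conventions and notations}
We fix $T\subset B\subset G$, with unipotent radical $U$, Weyl group $W$ and weight lattice $\bX=X_*(T^\vee)$. An invariant form identifies $\fg^*$ with $\fg$, and $\on{Lie}T^\vee=\ft^*$ with $\ft$. Let $\tg=G\times^B\fb$, with its maps to $\fg$ and $\ft$. The line bundles $\cO(\nu)$ on $\tg$ are normalized to be globally generated for dominant $\nu\in\bX$. A superscript ``$\reg$'' denotes the preimage of $\fg^\reg$. We use freely that $\tg^\reg=\fg^\reg\times_\Sigma\ft$, and that $G\times\Sigma\to\fg^\reg$, $(g,c)\mapsto\Ad_g\kappa(c)$, is a torsor under the smooth group scheme $J$ (cf. \cite{Ko1}, \cite[\S\S2.4, 3.1]{Zh}).

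Let $T_K\subset K$ be a maximal torus with $\varphi(T_K)\subset T^\vee$. We write $\fa$ for its Lie algebra, $\La$ for its cocharacter lattice, $\La^+$ for the dominant cone, $W_K$ for the Weyl group, and $W_\la$ for the stabilizer of $\la\in\La$. Put $\fc=\fa\git W_K$. The maps $\La\to\bX$ and $\fa\to\ft$ are also called $\varphi$. The inclusion of the point $t^\la$ is $i_\la$.

For an affine scheme $Z$, the ring of functions is $\cO_Z$. Thus $H^*(BT_K)=\cO_\fa$ and $H^*(BK)=\cO_\fc$. Signs are normalized as in the geometric Satake equivalence, and the cohomological grading is used only through its parity.

\section{Proof of Theorem \ref{finite}}\label{Proof I}

\subsection{Generalities on ring objects}
In this subsection $\cF$ is any ring object on $\Gr_K$ and $\cA=H_K(\cF)$. We call $\cF$ \emph{even} if
\begin{itemize}
\item its $!$-restriction to each Schubert variety is a direct sum of bounded constructible complexes, and
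\item on each connected component of $\Gr_K$, all the groups $H^*(i_\la^!\cF)$ lie in degrees of a single parity.
\end{itemize}
Put
\[\cF_\la=H^*_{T_K}(i_\la^!\cF),\qquad \cF^\ab=\bigoplus_{\la\in\La}\cF_\la.\]
This is the cohomology of the pullback of $\cF$ to $\Gr_{T_K}$. It is a $\La$-graded $\cO_\fa$-algebra, on which $W_K$ acts by algebra automorphisms. A superscript $\hbar$ denotes the versions that are also equivariant for loop rotation. For $\la\in\La^+$, let $\cA_{\leq\la}$ and $\cA_{<\la}$ be the cohomology with supports in $\overline{\Gr}{}^\la_K$ and in its boundary.

The next lemma extends the abelianization and the filtration of \cite[\S\S5, 6]{BFN1} to even ring objects.

\begin{lem}\label{loc}
Assume that $\cF$ is even.
\begin{enumerate}
\item Each $\cF_\la$ is free over $\cO_\fa$, and $\cA$ is free over $\cO_\fc$. The algebras $\cA^\hbar$ and $\cF^{\ab,\hbar}$ are flat deformations of $\cA$ and $\cF^\ab$ over $\bC[\hbar]$.
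\item Direct image from the fixed points is an isomorphism of algebras
\begin{equation}\label{localization}
\cF^\ab\otimes_{\cO_\fa}\bC(\fa)\xrightarrow{\ \sim\ }\cA\otimes_{\cO_\fc}\bC(\fa).
\end{equation}
If $\cF^\ab$ is commutative, then so is $\cA$, and the resulting embedding $\cA\to\cF^\ab\otimes_{\cO_\fa}\bC(\fa)$ is Poisson.
\item The $\cA_{\leq\la}$ are subspaces of $\cA$ that span it. We have $\cA_{<\la}=\sum_{\la'<\la}\cA_{\leq\la'}$, and there are exact sequences
\[0\to\cA_{<\la}\to\cA_{\leq\la}\xrightarrow{\ \sigma_\la\ }\cF_\la^{W_\la}\to0.\]
If $x\in\cA_{\leq\la}$ and $y\in\cA_{\leq\eta}$, then $xy\in\cA_{\leq\la+\eta}$ and $\sigma_{\la+\eta}(xy)=\sigma_\la(x)\sigma_\eta(y)$.
\end{enumerate}
\end{lem}

\begin{proof}
The reductive quotient of the stabilizer of $t^\la$ in $K(\cO)$ is the centralizer $K_\la$ of $\la$. It is connected, with Weyl group $W_\la$. Up to an even shift, the equivariant cohomology of the $!$-restriction of $\cF$ to $\Gr^\la_K$ is therefore
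\[H^*_{K_\la}(i_\la^!\cF)=\cF_\la^{W_\la}.\]
By the parity assumption, the spectral sequences for the equivariant cohomology of $i^!_\la\cF$ degenerate. So $\cF_\la$ is free over $\cO_\fa$, and $\cF_\la^{W_\la}$ is free over $\cO_\fa^{W_\la}$, hence over $\cO_\fc$. By parity again, the long exact sequence obtained by adding one orbit to a closed union of orbits breaks into short exact sequences. The same holds with loop rotation. This proves (1), and all of (3) except the last sentence.

We turn to (2). The weights of $T_K\times\Gm$ on the Iwahori orbits in $\Gr_K$ have the form $\beta+n\hbar$, with $\beta$ a root of $K$. By the localization theorem, direct image from the fixed points becomes an isomorphism once we invert the elements of $\cO_\fa[\hbar]$ that are not divisible by $\hbar$. So every class has a unique finite expansion $x=\sum_\la i_{\la*}x_\la$ with localized coefficients $x_\la$.

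We claim that $x\mapsto\sum x_\la$ is multiplicative on $\cA^\hbar$. Let $y\in\cA^\hbar$. The twisted product $x\,\tilde\boxtimes\,y$ on $\Gr_K\tilde\times\Gr_K$, and hence the product $xy$, makes sense for any class $x\in H^*_{T_K\times\Gm}(\Gr_K,\cF)$. It is $\cO_\fa[\hbar]$-linear in $x$, so we may suppose that $x=i_{\la*}x_\la$. Then $x\,\tilde\boxtimes\,y$ is supported on the fibre over $t^\la$ of the first projection. This fibre is a copy of $\Gr_K$, on which $T_K\times\Gm$ acts through conjugation by $t^\la$. The convolution map restricts on it to translation by $t^\la$. Substituting $y=\sum i_{\eta*}y_\eta$ gives
\[xy=\sum_\eta i_{\la+\eta\,*}(x_\la y_\eta),\]
where $x_\la y_\eta$ is the product in the localization of $\cF^{\ab,\hbar}$. This proves the claim. Reducing modulo $\hbar$ gives \eqref{localization}, and dividing commutators by $\hbar$ gives the statement on brackets.

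Finally, let $x\in\cA_{\leq\la}$. Then $x_{\la'}=0$ unless $t^{\la'}\in\overline{\Gr}{}^\la_K$. Restricting $x$ to the open orbit and then to $t^\la$ shows that
\[\sigma_\la(x)=e_\la x_\la,\qquad e_\la=\prod_{\beta>0}\beta^{\langle\beta,\la\rangle},\]
since $e_\la$ is the Euler class of the tangent space to $\Gr^\la_K$. If $y\in\cA_{\leq\eta}$, then $xy$ is supported on $\overline{\Gr}{}^{\la+\eta}_K$. Its coefficient at $\la+\eta$ is $x_\la y_\eta$, because $\la'+\eta'=\la+\eta$ with $\la'\leq\la$ and $\eta'\leq\eta$ forces $\la'=\la$ and $\eta'=\eta$. As $e_{\la+\eta}=e_\la e_\eta$, the proof is complete.
\end{proof}

\subsection{Review of the costalks of $\cR$ and $\cE$}\label{review}
The ring object $\cR$ is even, by the parity vanishing for the costalks of the $\IC_\nu$. Ginzburg and Riche \cite{GR} identify $\cR^{\ab,\hbar}$ with the algebra of asymptotic differential operators on $G/U$. At $\hbar=0$ this is a $G$-equivariant isomorphism of $\bX$-graded $\cO_\ft$-algebras
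\begin{equation}\label{GR}
\cR^\ab\cong\Gamma(T^*(G/U),\cO)=\bigoplus_{\nu\in\bX}\Gamma(\tg,\cO(\nu)).
\end{equation}
In particular $\cR_0=\cO_{\fg\times_\Sigma\ft}$ and $\cR_0^W=\cO_\fg$. The commutator with a linear function $\xi\in\fg$ is $\hbar$ times the action of $\xi$. The group $W$ acts on $\cR^\ab$ by automorphisms that fix $\cO_\fg$, commute with $G$, and send $\cR_\nu$ to $\cR_{w\nu}$.

The algebra $\cR^\ab$ is finitely generated, as observed in \cite{GR}. Indeed, choose generators $\nu_1,\dots,\nu_k$ of the monoid of dominant weights. The bundles $\cO(\nu_i)$ are globally generated, so the total space of $\bigoplus\cO(-\nu_i)$ is proper over an affine variety. Its ring of functions is therefore finitely generated, and it surjects onto the sum of the $\cR_\nu$ over dominant $\nu$. The other chambers are obtained by applying $W$. Explicit generators in each dominant degree are given by \cite[Theorem 1.3]{Zh}.

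The costalks of $\cE$ are one dimensional and lie in even degrees. The algebra $\cE^\ab$ is the coordinate ring of $M_C(T_K,N)$. By \cite[\S4]{BFN1} it is a finitely generated commutative algebra
\[\cE^\ab=\bigoplus_{\la\in\La}\cO_\fa\,r^\la,\]
and $r^\la r^\eta$ is a nonzero element of $\cO_\fa$ times $r^{\la+\eta}$.

\subsection{The abelianized algebra}\label{abelian}
From now on $\cF=\varphi^!\cR\otimes^!\cE$. It is even, since a component of $\Gr_K$ maps into a single component of $\Gr_{G^\vee}$. Its costalks are
\begin{equation}\label{costalk}
\cF_\la=\cR_{\varphi(\la)}\otimes_{\cO_\ft}\cE_\la,
\end{equation}
and the product is taken factor by factor. So $\cF^\ab$ is commutative, and Lemma \ref{loc} shows that $\cA$ is a commutative Poisson algebra.

The subalgebra $\cA_{\leq0}=\cO_{\fg\times_\Sigma\fc}$ defines the map $\mu:M\to\fg$. For $\xi\in\fg$, $a\in\fa^*$ and $x\in\cF_\la$ we have, with a suitable choice of signs,
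\begin{equation}\label{brackets}
\{\xi,x\}=\xi\cdot x,\qquad\{a,x\}=\langle a,\la\rangle x.
\end{equation}
The first formula comes from \S\ref{review}, and shows that $\mu$ is a moment map. The second holds because conjugation by $t^\la$ shifts $a$ by $\langle a,\la\rangle\hbar$.

We introduce the smooth irreducible variety
\[Y=\tg\times_\ft\fa=G\times^B\{(a,x):a\in\fa,\ x\in\varphi(a)+\fu\}.\]
It is proper over $\fg\times\fa$, and $Y^\reg=\fg^\reg\times_\Sigma\fa$.

\begin{lem}\label{Hartogs}
For every $\la\in\La$, the $\cO_\fg$-module $\cF_\la$ is equal to its module of sections over $\fg^\reg$. Consequently
\[\cF_\la=\Gamma(Y^\reg,\cO(\varphi(\la)))\,r^\la.\]
\end{lem}

\begin{proof}
Put $\nu=\varphi(\la)$. The second assertion follows from the first by \eqref{GR} and \eqref{costalk}, since $\tg^\reg\to\fg^\reg$ is finite. For the first, the action of $W$ on $\cR^\ab$ allows us to replace $\varphi$ by $w\circ\varphi$ for any $w\in W$.

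Choose a generic $\la'\in\La\otimes\mathbb Q$ close to $\la$, and arrange that $\varphi(\la')$ is dominant. Then $\nu$ is dominant. Moreover, the roots of $G$ that vanish on $\varphi(\fa)$ are those orthogonal to $\varphi(\la')$. They are therefore the roots of the Levi factor $L$ of a standard parabolic subgroup $P$, and $\nu$ is a character of $P$.

The map $\tg\to\fg$ is proper and generically finite, the canonical bundle of $\tg$ is trivial, and $\cO(\nu)$ is globally generated. So $H^{>0}(\tg,\cO(\nu))=0$ by the Grauert--Riemenschneider theorem. Since $\tg\to\ft$ is flat, base change gives
\[\cR_\nu\otimes_{\cO_\ft}\cO_\fa=\Gamma(Y,\cO(\nu)).\]
Let $\cN_L$ be the nilpotent cone of $\fl$, and put
\[Y_P=G\times^P\{(a,x):a\in\fa,\ x\in\varphi(a)+\cN_L+\fu_P\}.\]
This variety is normal, because $\cN_L$ is \cite{Ko1}. The map $Y\to Y_P$ is proper and birational, and $\cO(\nu)$ descends to $Y_P$. Hence $\Gamma(Y,\cO(\nu))=\Gamma(Y_P,\cO(\nu))$. It remains to check that $Y_P\setminus Y_P^\reg$ has codimension at least two.

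The fibres of $Y_P\to\fa$ are irreducible of the same dimension, and each contains regular elements. So the part of $Y_P\setminus Y_P^\reg$ lying over a proper closed subset of $\fa$ has codimension at least two. For generic $a$ the centralizer of $\varphi(a)$ is $\fl$. In that case an element of $\varphi(a)+n+\fu_P$, with $n\in\cN_L$, is conjugate to $\varphi(a)+n$, and it is regular exactly when $n$ is regular in $\fl$. The non-regular elements of $\cN_L$ have codimension at least two.
\end{proof}

Choose a basis $\la_1,\dots,\la_r$ of $\La$ and nonzero elements $z_i\in\cF_{\la_i}$. By the lemma, $\cF^\ab$ is a domain and
\begin{equation}\label{generic}
\cF^\ab\otimes_{\cF_0}\bC(Y)=\bC(Y)[z_1^{\pm1},\dots,z_r^{\pm1}].
\end{equation}

\subsection{Proof of Theorem \ref{finite}}
By \eqref{localization} and \eqref{generic}, $\cA$ is a commutative domain. We prove finite generation in three steps.

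\medskip

(i) Grade the finitely generated algebra $\cR^\ab\otimes_{\cO_\ft}\cE^\ab$ by $\bX$, placing $\cR_\nu\otimes\cE_\la$ in degree $\nu-\varphi(\la)$. Its part of degree zero is $\cF^\ab$, which is therefore finitely generated. In the same way
\[\cF^+=\bigoplus_{\la\in\La^+}\cF_\la\]
is finitely generated. It is the part of degree zero of $\cF^\ab\otimes\bC[\La^+]$, where $\cF_\la\otimes e^\eta$ has degree $\la-\eta$.

\medskip

(ii) Consider the subalgebra
\[\gr\cA=\bigoplus_{\la\in\La^+}\cF_\la^{W_\la}\subset\cF^+.\]
An element $x\in\cF_\la$ is a root of the monic polynomial $\prod_{w\in W_\la}(Z-wx)$. Apart from the leading one, the coefficients lie in the spaces $\cF_{k\la}^{W_\la}$ with $k\geq1$, and $W_{k\la}=W_\la$. So $\cF^+$ is integral over $\gr\cA$. By (i) and the Artin--Tate lemma, $\gr\cA$ is finitely generated.

\medskip

(iii) Lift a finite set of homogeneous generators of $\gr\cA$ through the maps $\sigma_\la$, and let $\cA'\subset\cA$ be the subalgebra generated by the lifts. Lemma \ref{loc}(3) gives $\cA_{\leq\la}\subset\cA'+\sum_{\la'<\la}\cA_{\leq\la'}$. By induction on the dominance order, $\cA'=\cA$. \qed

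\section{Proof of Theorem \ref{regular}}\label{Proof II}

\subsection{Restriction to the Kostant section}
By \cite{BF}, the derived Satake equivalence identifies equivariant cohomology, as a tensor functor, with restriction to the Kostant section. Applied to $\cR$, this gives a $G$-equivariant isomorphism of $\cO_\Sigma$-algebras
\begin{equation}\label{BF}
H_{G^\vee}(\cR)\cong\cO_{G\times\Sigma},
\end{equation}
under which the moment map is $(g,c)\mapsto\Ad_g\kappa(c)$. Evaluation at $g=1$ is a homomorphism $\epsilon:H_{G^\vee}(\cR)\to\cO_\Sigma$ whose restriction to $\cO_\fg$ is $\kappa^*$.

Let $\omega$ be the dualizing complex of $\Gr_{G^\vee}$. Since $H_{G^\vee}(\IC_\nu)$ is free of finite rank over $\cO_\Sigma$, Verdier duality gives
\[\on{Hom}^*(\IC_\nu,\omega)=\on{Hom}_{\cO_\Sigma}(H_{G^\vee}(\IC_\nu),\cO_\Sigma).\]
So on each summand $\IC_\nu$ of $\cR$, the map $\epsilon$ comes from a finite sum of morphisms to shifts of $\omega$. Apply the functor $\varphi^!(-)\otimes^!\cE$, which sends $\omega$ to $\cE$. We obtain linear maps
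\[\epsilon_\cA:\cA\to\cC,\qquad\epsilon^\ab:\cF^\ab\to\cE^\ab.\]
They come from morphisms of complexes. They are therefore compatible with the filtrations, the maps $\sigma_\la$, the actions of $W_K$, and the isomorphisms \eqref{localization}.

\begin{lem}\label{slice}
The maps $\epsilon_\cA$ and $\epsilon^\ab$ are algebra homomorphisms. They induce isomorphisms
\[\cA\otimes_{\cO_\fg}\cO_\Sigma\cong\cC,\qquad\cF^\ab\otimes_{\cO_\fg}\cO_\Sigma\cong\cE^\ab,\]
where $\cO_\fg\to\cO_\Sigma$ is $\kappa^*$.
\end{lem}

\begin{proof}
On the costalk at $t^\nu$, our morphisms to $\omega$ induce the composite
\[\epsilon_\nu:\cR_\nu\xrightarrow{\ i_{\nu*}\ }H_{G^\vee}(\cR)\otimes_{\cO_\Sigma}\cO_\ft\xrightarrow{\ \epsilon\ }\cO_\ft.\]
Lemma \ref{loc}(2), applied to $\cR$, shows that $\sum\epsilon_\nu:\cR^\ab\to\cO_\ft$ is a homomorphism of $\cO_\ft$-algebras. In terms of \eqref{costalk} we have $\epsilon^\ab(x\otimes r^\la)=\epsilon_{\varphi(\la)}(x)r^\la$. So $\epsilon^\ab$ is multiplicative, and by \eqref{localization} so is $\epsilon_\cA$. Both restrict to $\kappa^*$ on $\cO_\fg$.

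The scheme $\tg\times_\fg\kappa(\Sigma)$ is isomorphic to $\ft$. By \eqref{GR}, the module $\cR_\nu\otimes_{\cO_\fg}\cO_\Sigma$ is the space of sections of $\cO(\nu)$ over it. It is thus an invertible $\cO_\ft$-module, and its product with the module for $-\nu$ is all of $\cO_\ft$. It follows that $\epsilon_\nu(\cR_\nu)\epsilon_{-\nu}(\cR_{-\nu})=\cO_\ft$. Hence $\epsilon_\nu$ induces a surjection $\cR_\nu\otimes_{\cO_\fg}\cO_\Sigma\to\cO_\ft$, which must be an isomorphism. This proves the assertion for $\cF^\ab$.

Taking invariants gives $\cF_\la^{W_\la}\otimes_{\cO_\fg}\cO_\Sigma\cong\cE_\la^{W_\la}$. Enumerate $\La^+$ so that every initial union of orbits is closed. This gives increasing filtrations of $\cA$ and $\cC$ with subquotients $\cF_\la^{W_\la}$ and $\cE_\la^{W_\la}$. The filtration of $\cA$ is by $\cO_\fg$-submodules. The assertion for $\cA$ follows by induction, using the five lemma and the right exactness of the tensor product.
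\end{proof}

\subsection{Proof of Theorem \ref{regular}}
Lemma \ref{slice} says that $M\times_\fg\kappa(\Sigma)\cong M_C(K,N)$. In particular $J$ acts on $M_C(K,N)$. Pull back the $J$-torsor $G\times\Sigma\to\fg^\reg$ along $\mu$. Since $\mu$ is $G$-equivariant, the result is a $J$-torsor
\begin{equation}\label{torsor}
G\times M_C(K,N)\to M^\reg.
\end{equation}

An $\cO_\fg$-module equals its module of sections over $\fg^\reg$ if and only if its local cohomology along $\fg\setminus\fg^\reg$ vanishes in degrees $0$ and $1$. This condition is preserved by direct summands, extensions and increasing unions. It holds for $\cF_\la$ by Lemma \ref{Hartogs}. So it holds for $\cF_\la^{W_\la}$, and hence for $\cA$. \qed

\begin{rmk}\label{action}
The proof also determines the action of $J$. The group scheme $J\times_\Sigma\ft$ fixes the section $\ft\cong\tg\times_\fg\kappa(\Sigma)$ of $\tg$. It therefore lies in the corresponding family of Borel subgroups, and so has a homomorphism $\theta_G$ to $T$. By Lemma \ref{slice}, it acts on $r^\la$ as it acts on the fibre of $\cO(\varphi(\la))$, that is, through $\theta_G$ and the character of $T$ defining this bundle. In view of \eqref{localization}, this fixes the action on $M_C(K,N)$ over the generic point of $\fc$. By flatness it fixes the action everywhere.
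\end{rmk}

\begin{cor}\label{normal}
The variety $M$ is normal.
\end{cor}

\begin{proof}
The Coulomb branch $M_C(K,N)$ is normal \cite[\S6]{BFN1}. The map \eqref{torsor} is smooth and surjective, so the irreducible variety $M^\reg$ is normal. Its ring of functions is then integrally closed, and this ring is $\cA$.
\end{proof}

\section{Proof of Theorem \ref{Main} and of its corollaries}\label{Proof III}

\subsection{The Liouville form}
Let $\bK$ be the fraction field of $\cF^\ab$. By \eqref{generic} and \eqref{localization},
\[\bK=\bC(Y)(z_1,\dots,z_r),\]
and $\bK$ is a finite extension of $\bC(M)$ compatible with the Poisson brackets. Put $n=\dim G/B$. Then $\dim Y=2n+r$ and $\dim M=2n+2r$, as stated in Theorem \ref{Main}.

The fibres of the smooth map $Y\to\fa$ are twisted cotangent bundles of $G/B$. They carry a relative symplectic form $\omega_{Y/\fa}$ with moment map $Y\to\fg$. Let $a_1,\dots,a_r$ be the basis of $\fa^*$ dual to $\la_1,\dots,\la_r$. Then
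\[\Omega_Y=\omega_{Y/\fa}^n\wedge da_1\wedge\dots\wedge da_r\]
is a nowhere vanishing form of top degree on $Y$.

\begin{lem}\label{Liouville}
The Poisson structure of $M$ is generically nondegenerate. Let $\Omega$ be the rational form of top degree inverse to its Pfaffian. Up to a nonzero constant, the pullback of $\Omega$ to $\bK$ is
\[\Omega_Y\wedge\frac{dz_1}{z_1}\wedge\dots\wedge\frac{dz_r}{z_r}.\]
\end{lem}

\begin{proof}
The field $\bC(Y)$ is generated by $\cO_\fg$ and $\cO_\fa$. By \eqref{brackets}, its bracket is the Lie--Poisson bracket on $\cO_\fg$, with $\cO_\fa$ central. The fibres of $Y^\reg\to\fa$ are regular adjoint orbits, so this is the bracket defined by $\omega_{Y/\fa}$.

Complete $a_1,\dots,a_r$ by elements $y_1,\dots,y_{2n}$ to a transcendence basis of $\bC(Y)$. Write the Poisson bivector in the coframe $dy_i,\ da_j,\ dz_j/z_j$. By \eqref{brackets}, the form $da_j$ pairs to $1$ with $dz_j/z_j$, and to $0$ with every other member of the coframe. Expanding along these rows shows that the Pfaffian is $\pm\on{Pf}(\{y_i,y_k\})$. The brackets $\{y_i,z_j\}$ and $\{z_i,z_j\}$ do not contribute. Finally, $\Omega_Y$ is a constant multiple of $\on{Pf}(\{y_i,y_k\})^{-1}\,dy\wedge da$.
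\end{proof}

\begin{prop}\label{nopoles}
Let $M'\to M$ be a proper birational morphism with $M'$ normal. Then $\ord_D\Omega\geq0$ for every prime divisor $D\subset M'$.
\end{prop}

\begin{proof}
Let $D'$ be a prime divisor over $D$ in the normalization of $M'$ in $\bK$. Let $e$ be its ramification index, and put $v=\ord_{D'}$. The Hurwitz formula gives
\[1+\ord_{D'}\Omega=e\,(1+\ord_D\Omega).\]
So it is enough to prove that $1+\ord_{D'}\Omega>0$.

The valuation $v$ is nonnegative on $\cA$. It is therefore nonnegative on $\cO_\fg$, and on $\cO_\fa$, which is integral over $\cO_\fc$. Since $Y$ is proper over $\fg\times\fa$, the restriction of $v$ to $\bC(Y)$ has a centre $y\in Y$. There are two cases.

\medskip

(i) Suppose that $y$ is not the generic point. Choose \'etale coordinates $u_1,\dots,u_m$ on a neighbourhood of $y$, where $m=\dim Y$, such that $u_1$ vanishes at $y$. Then $v(u_i)\geq0$ for all $i$, and $v(u_1)>0$. Since $\Omega_Y$ vanishes nowhere, Lemma \ref{Liouville} gives
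\[\Omega=h\,u_1\cdots u_m\cdot\frac{du_1}{u_1}\wedge\dots\wedge\frac{du_m}{u_m}\wedge\frac{dz_1}{z_1}\wedge\dots\wedge\frac{dz_r}{z_r},\]
where $h$ is a unit at $y$. A wedge product of logarithmic differentials has at most a simple pole along any divisor. Hence $1+\ord_{D'}\Omega\geq v(u_1)>0$.

\medskip

(ii) Suppose that $y$ is the generic point, so that $v$ is trivial on $\bC(Y)$. By \eqref{localization} and \eqref{generic}, the subring of $\bK$ generated by $\cA$ and $\bC(Y)$ is $\bC(Y)[z_1^{\pm1},\dots,z_r^{\pm1}]$. The valuation $v$ is nonnegative on this ring, so it has a centre on $Y\times\Gm^r$. The form $\Omega$ is regular on that smooth variety. Hence $\ord_{D'}\Omega\geq0$.
\end{proof}

\subsection{Proof of Theorem \ref{Main}}
By Theorem \ref{finite} and Corollary \ref{normal}, $M$ is an irreducible normal variety of finite type. The Pfaffian $\Omega^{-1}$ is a regular section of the anticanonical bundle of the smooth locus. By Proposition \ref{nopoles} with $M'=M$, it vanishes along no divisor, and so it vanishes nowhere. Thus the smooth locus is symplectic, and $\Omega$ trivializes the canonical sheaf of $M$.

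Now apply Proposition \ref{nopoles} to a resolution. It shows that $M$ has canonical singularities. These are rational \cite{El}, so $M$ is Cohen--Macaulay, and therefore Gorenstein. On a variety with canonical singularities, every differential form on the smooth locus extends to a resolution \cite[Theorem 1.4]{GKKP}. Hence $M$ has symplectic singularities. It has finitely many symplectic leaves by \cite{Ka}. \qed

\begin{rmk}
Let $S\subset\fg$ be a Slodowy slice. The scheme $\mu^{-1}(S)$ also has symplectic singularities. Indeed, $G\times\mu^{-1}(S)\to M$ is smooth, so $\mu^{-1}(S)$ is normal with canonical singularities, and its smooth locus is its intersection with that of $M$. This locus is symplectic because $S$ is a Poisson transversal. For $W^b_G$ this covers the punctures labelled by arbitrary nilpotent orbits. Theorem \ref{Main} with $N=(\fg^\vee)^{\oplus g}$ covers the genus $g$ variants of \cite[\S5]{BFN2}.
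\end{rmk}

\subsection{Proof of the corollaries}
Corollary \ref{MT} is Theorem \ref{Main} for the group $G^b$.

\begin{proof}[Proof of Corollary \ref{spherical}]
By Luna's slice theorem, $X\cong G^\vee\times^KN$ for a reductive subgroup $K$, possibly disconnected, and a representation $N$ of $K$. The stacks $X/G^\vee$ and $N/K$ are isomorphic, so they have the same stack of triples. The ring object of $X$ is therefore the direct image of $\cE$ along $\Gr_K\to\Gr_{G^\vee}$. By the projection formula, the S-dual of $T^*X$ \cite{Na} is
\[\Spec H^*_{K(\cO)}(\Gr_K,\varphi^!\cR\otimes^!\cE).\]
Since $\Gr_K=\Gr_{K^\circ}$, this is the quotient of the variety $M$ for $K^\circ$ by the finite group $K/K^\circ$, which acts by Poisson automorphisms. Such a quotient has symplectic singularities \cite[Proposition 2.4]{Bea}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{parabolic}]
Assume that $P\supset B$, and let $L$ be its standard Levi factor. A subscript $L$ denotes the objects $\Sigma,\kappa,J,\theta$ for $L$. Put $Z=T^*(G/U_P)=G\times^{U_P}\fp$. We show that $\Gamma(Z,\cO)$ is the algebra $\cA$ for the group $G\times L$, the diagonal map $L^\vee\to G^\vee\times L^\vee$, and $N=0$. Closely related identifications appear in \cite{Ma,GW}.

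\medskip

(i) We first describe the open set $Z^\circ\subset Z$ where the element of $\fp$ is regular in $\fg$. Its complement has codimension at least two, since the same is true of $\tg\setminus\tg^\reg$.

Take the Kostant sections through $e=\sum e_\alpha$, the sum over simple roots, and through the corresponding sum $e_L$ for $L$. For $c\in\Sigma_L$ put $x(c)=\kappa_L(c)+e-e_L$. This element lies in $\fp\cap(e+\fb^-)$. By \cite{Ko2} it is regular, and it is conjugate to a value of $\kappa$ by an element of $U^-$ that depends algebraically on $c$. We use this to identify its centralizer with $J$.

We have $(G\times^P\fp)^\reg=\fg^\reg\times_\Sigma\Sigma_L$; see \cite[\S2.4]{Zh}. Hence $(g,c)\mapsto[g,x(c)]$ is a $J$-torsor $G\times\Sigma_L\to(G\times^P\fp)^\reg$. In particular the centralizer of $x(c)$ lies in $P$. Projecting it to $L$ defines a homomorphism $\iota:J\times_\Sigma\Sigma_L\to J_L$ with $\theta_L\circ\iota=\theta_G$. Since $Z^\circ$ is the natural $L$-torsor over $(G\times^P\fp)^\reg$, we get
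\begin{equation}\label{Z}
Z^\circ\cong(G\times L\times\Sigma_L)/J,\qquad j\cdot(g,l,c)=(gj^{-1},\,l\,\iota(j)^{-1},\,c).
\end{equation}

\medskip

(ii) Next we describe $M^\reg$. Apply Theorem \ref{regular} to the identity map of $L^\vee$. Together with \eqref{BF}, it shows that $M_C(L^\vee,0)\cong J_L$, with $J_L$ acting by translation. Now apply it to the diagonal map. By Remark \ref{action}, an element $(j,j')$ of $J\times J_L$ acts on $M_C(L^\vee,0)$ as translation by $\iota(j)j'$. Therefore
\begin{equation}\label{Mreg}
M^\reg\cong(G\times L\times\Sigma_L)/J,\qquad j\cdot(g,l,c)=(gj^{-1},\,l\,\iota(j),\,c).
\end{equation}

\medskip

(iii) Let $\tau$ be the automorphism of $L$ obtained by composing the pinned automorphism $-w_{0,L}$ with conjugation by $\rho_L^\vee(-1)$. Then $-d\tau$ preserves $\kappa_L(\Sigma_L)$ and fixes all invariant polynomials, so it fixes each $\kappa_L(c)$. For generic $c$ the centralizer of $\kappa_L(c)$ is a maximal torus. On this torus $\tau$ acts as inversion composed with an element of the Weyl group. That element fixes the regular element $\kappa_L(c)$, so it is trivial. Hence $\tau$ acts on $J_L$ by inversion, and $(g,l,c)\mapsto(g,\tau(l),c)$ identifies \eqref{Z} with \eqref{Mreg}.

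\medskip

(iv) Theorem \ref{regular} now gives $\Gamma(Z,\cO)=\Gamma(Z^\circ,\cO)\cong\cA$. So this ring is finitely generated, and its spectrum $\overline Z$ is normal with canonical singularities. The variety $Z$ is quasi-affine, so it is open in $\overline Z$. Its complement has codimension at least two, because $Z$ and $\overline Z$ have the same functions. The canonical symplectic form of $Z$ therefore extends to a symplectic form on the smooth locus of $\overline Z$. By \cite[Theorem 1.4]{GKKP} it extends to a resolution.
\end{proof}

\end{document}
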